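\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumerate,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\xra}{\xrightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\A}{\mathbf{A}_n^k}
\newcommand{\J}{\mathcal{J}}
\newcommand{\KO}{\widetilde{KO}}
\newcommand{\PD}{Poincar\'e duality}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}

\title[Manifolds in the metastable range]{Diffeomorphism and suspension homotopy types of manifolds in the metastable range}
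\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify $(n-1)$-connected almost closed smooth $(2n+k)$-manifolds up to diffeomorphism for $k\le n-2\lceil\log_2n\rceil-8$, which is the metastable range up to a logarithmic term. The homology and the tangent bundle are arbitrary. The invariants are a finite spectrum, a nonsingular quadratic form on it and a stable vector bundle, and every such triple occurs. For $k=2$ and $n\ge20$ we deduce an integral description of the suspension, including $2$-torsion, and decide which cases are realized. For fixed $k$ and almost all $n$ we also classify \PD\ complexes, and each of their suspensions, up to homotopy equivalence.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{sect:intro}

So and Theriault \cite{ST} decomposed the suspension of a $4$-manifold in order to study its gauge groups and generalized cohomology. Similar decompositions were then found for $6$-manifolds \cite{Huang,CS}. Li and Zhu \cite{LZ} took up $(n-1)$-connected $(2n+2)$-dimensional \PD\ complexes, treating $6$-manifolds integrally and the cases $3\le n\le5$ away from $2$. They note that their cohomology operations no longer suffice when $n\ge6$, and they leave open which of the listed homotopy types come from manifolds.

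Behind these questions lies the classification of $(n-1)$-connected $(2n+k)$-manifolds themselves. Wall carried it out, up to homotopy spheres, for $k=0,1$ \cite{Wall62,Wall67}. For $k=2$ there are classifications of manifolds with torsion-free homology under further hypotheses \cite{Tamura,Ishimoto}, and of stably parallelizable manifolds for most $n$ \cite{FP}; see \cite{Wang} for torsion-free \PD\ complexes. For general $k$ in the metastable range, that is, for $k$ less than about $n$, one has Wall's exact sequences for thickenings \cite{Wall66} and the study of manifolds within one tangential homotopy type in \cite{MTW}. Stolz \cite{Stolz} and Burklund, Hahn and Senger \cite{BHS1,BHS2} studied the boundary spheres and inertia groups, and \cite{BHS2} presents this as a step toward a general classification in the metastable range. In this paper we give such a classification, and we read off the suspension homotopy types from it.

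Throughout, $d=2n+k$ and
\begin{equation}\label{range}
0\le k\le n-2\lceil\log_2n\rceil-8.
\end{equation}
An \emph{almost closed} manifold is a compact oriented smooth manifold $W$ whose boundary is a homotopy sphere. Let $\A$ be the homotopy category of finite complexes whose cells, apart from the base point, have dimensions in $[n,n+k]$. It is equivalent to the corresponding category of finite spectra, and Spanier--Whitehead duality gives an involution $X^*=\Sigma^dDX$ on it. An $(n-1)$-connected almost closed $d$-manifold $W$ has the homotopy type of some $X\in\A$, and
\[M=W/\partial W\simeq X\cup_fe^d .\]

Let $D_2X=(X\wedge X)_{h\Z/2}$, with transfer $\tr\colon D_2X\to X\wedge X$. A \emph{quadratic form} on $X$ is an element $q\in\pi_d^s(D_2X)$. It is \emph{nonsingular} if
\[\lambda=\tr(q)\in\pi^s_d(X\wedge X)=\{X^*,X\}\]
is an equivalence. A \emph{quadratic triple} $(X,q,\nu)$ consists of $X\in\A$, a nonsingular quadratic form $q$ on $X$, and any class $\nu\in\KO(X)$. An isomorphism of triples is a homotopy equivalence preserving $q$ and $\nu$. We shall use natural homomorphisms
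\begin{gather*}
P\colon\pi^s_i(D_2X)\to\pi_{i-1}(X),\qquad E\colon\pi^s_i(D_2X)\to\pi^s_{i+1}(D_2\Sigma X),\\
\J\colon\KO(X^*)\to\pi_{d-1}(X).
\end{gather*}
Here $P$ is the boundary map of the metastable EHP sequence, $E$ is induced by the diagonal of $S^1$, and $\J$ is a desuspension of the $J$-homomorphism constructed in Section \ref{sect:thom}.

\begin{theorem}\label{thm:main}
Assume \eqref{range}. Every $(n-1)$-connected almost closed $d$-manifold $W\simeq X$ carries a nonsingular quadratic form $q_W$ with the following properties, where $\nu_W$ denotes the stable normal bundle.
\begin{enumerate}[1.]
\item The assignment $W\mapsto(X,q_W,\nu_W)$ is a bijection from oriented diffeomorphism classes of such manifolds to isomorphism classes of quadratic triples. It takes boundary connected sums to wedge sums.
\item Every isomorphism of triples is induced by an orientation-preserving diffeomorphism.
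\item The top cell of $M=W/\partial W$ is attached by
\begin{equation}\label{eq:f}
f=P(q_W)+\J(\nu_W\lambda),\qquad\lambda=\tr(q_W),
\end{equation}
and that of $\Sigma M$ by $P(Eq_W)+\Sigma\J(\nu_W\lambda)$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item For $k=0$ a triple is a free abelian group $H$ with a unimodular $(-1)^n$-quadratic form and a homomorphism $H\to\pi_n(BO)$. These are Wall's $n$-spaces, written by means of the Barratt--Mahowald splitting of $\pi_{n-1}(SO(n))$ \cite{BM}.
\item No relation ties $q$ to $\nu$. This fails for small $n$: on a $3$-connected $8$-manifold the normal bundle determines the parity of the intersection form.
\item The stable homotopy type of $X$ cannot be left out of the invariant, since $Y\vee Y^*$ occurs for every $Y\in\A$.
\item The form $q_W$ and the map $\J$ depend on one universal choice, made once for each pair $(n,k)$.
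\end{enumerate}
\end{remark}

The triple of a closed manifold is that of the complement of an open disc. Together with \cite{BHS2}, Theorem \ref{thm:main} gives the following.

\begin{corollary}\label{cor:closed}
Assume \eqref{range}. Two closed oriented $(n-1)$-connected smooth $d$-manifolds have isomorphic triples if and only if they differ by connected sum with a homotopy sphere. Moreover, there is a sublinear function $\epsilon$ such that the following hold when $k\le\frac25n-\epsilon(n)$.
\begin{enumerate}[1.]
\item If $d$ is odd, every triple belongs to a closed manifold.
\item If $d$ is even, every triple does so after adding copies of the triple of the Milnor or Kervaire plumbing. The group $\Theta_d$ of homotopy spheres acts freely and transitively on the closed manifolds with a given triple.
\end{enumerate}
\end{corollary}

Let $\phi(m)$ be the number of integers $0<i\le m$ with $i\equiv0,1,2,4\pmod 8$.

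\begin{corollary}\label{cor:period}
Fix $k$. In the range \eqref{range}, the monoid of $(n-1)$-connected almost closed $(2n+k)$-manifolds depends, up to isomorphism, only on $n$ modulo $\max(8,2^{\phi(k+1)})$. In particular it has period $8$ for $k\le6$.
\end{corollary}

Next let $k=2$. By Chang's theorem \cite{Chang,Baues}, every $X\in\mathbf A_n^2$ is uniquely a wedge of \emph{elementary complexes}. These are $S^n$, $S^{n+1}$, $S^{n+2}$, the Moore spaces $P^{n+1}(p^r)$ and $P^{n+2}(p^r)$, where $P^{m}(p^r)=S^{m-1}\cup_{p^r}e^m$, and
\begin{align*}
C_\eta&=S^n\cup_\eta e^{n+2},& C^s&=(S^n\vee S^{n+1})\cup_{(\eta,2^s)}e^{n+2},\\
C_r&=P^{n+1}(2^r)\cup_{i\eta}e^{n+2},& C^s_r&=(P^{n+1}(2^r)\vee S^{n+1})\cup_{(i\eta,2^s)}e^{n+2},
\end{align*}
where $i$ includes the bottom cell. Duality interchanges $S^n$ with $S^{n+2}$, $P^{n+1}(p^r)$ with $P^{n+2}(p^r)$, $C_r$ with $C^r$, and $C_r^s$ with $C_s^r$. The self-dual ones are $S^{n+1}$, $C_\eta$ and $C_r^r$. We call $C_\eta$ and all $C^r_r$ \emph{special} when $n\equiv3\pmod4$, and we call $C^1_1$ special when $n$ is even. No other complex is special. Put $\Lambda(X)=E\big(\pi_d^s(D_2X)\big)$.

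\begin{theorem}\label{thm:susp}
Let $n\ge20$ and $k=2$.
\begin{enumerate}[1.]
\item Let $W\simeq X_1\vee\dots\vee X_l$ be an $(n-1)$-connected almost closed $(2n+2)$-manifold, with each $X_i$ elementary, and let $M=W/\partial W$. Then
\[\Sigma M\simeq\Big(\bigvee_{i=1}^l\Sigma X_i\Big)\cup_\hbar e^{2n+3},\qquad \hbar=\sum_{i=1}^l\big(P(\kappa_i)+\Sigma\J(\xi_i)\big),\]
where $\kappa_i\in\Lambda(X_i)$ and $\xi_i\in\KO(X_i^*)$ are the components of $Eq_W$ and $\nu_W\lambda$.
\item The groups $\Lambda(C)$ are as follows. They vanish for all other elementary complexes $C$.
\[\begin{tabular}{lcccc}
\toprule
$n\bmod4$&$0$&$1$&$2$&$3$\\\midrule
$S^n$, $C^s$&$\Z/2$&$\Z/4$&$0$&$\Z/2$\\
$P^{n+1}(2)$&$\Z/2$&$\Z/2$&$0$&$0$\\
$P^{n+1}(2^r)$ $(r\ge2)$, $C_r^s$ $(s<r)$&$(\Z/2)^2$&$\Z/4$&$\Z/2$&$\Z/2$\\
$C_\eta$&$0$&$\Z/2$&$0$&$\Z/2$\\
$C_r$, $C_r^s$ $(s\ge r)$&$\Z/2$&$\Z/2$&$\Z/2$&$\Z/2$\\\bottomrule
\end{tabular}\]
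\item A family $(X_i,\kappa_i,\xi_i)_{1\le i\le l}$ arises in this way if and only if
\begin{enumerate}[(a)]
\item each elementary complex occurs as often as its dual, and
\item each self-dual $C$ occurs an even number of times, unless $C$ is special and $\kappa_i\ne0$ for some $X_i=C$.
\end{enumerate}
\end{enumerate}
\end{theorem}

In the decompositions of \cite{LZ} the top cell is attached to a single elementary complex. No bound of this kind holds in general.

\begin{corollary}\label{cor:indec}
Let $n\ge20$ and $n\equiv3\pmod4$. For each $N\ge1$ there is a closed smooth $(n-1)$-connected $(2n+2)$-manifold $M$ with $H_n(M)\cong\bigoplus_{r=1}^N\Z/2^r$ such that $\Sigma M$ is not a wedge of two non-contractible spaces.
\end{corollary}

Finally we turn to \PD\ complexes. Call $n$ \emph{$k$-generic} if \eqref{range} holds and no integer in $[n-1,n+2k+9]$ is a sum of at most $k+8$ positive integers of the form $2^a-2^b$. For fixed $k$, only $O((\log N)^{2k+16})$ integers $n\le N$ fail to be $k$-generic.

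\begin{theorem}\label{thm:PD}
Let $n$ be $k$-generic. For $X\in\A$ and $i\ge0$ there are natural isomorphisms
\[\pi_{d-1+i}(\Sigma^iX)\cong\pi^s_{d-1}(X)\oplus\pi^s_{d+i}(D_2\Sigma^iX),\]
under which suspension becomes $1\oplus E$. Let $M=X\cup_{(\alpha,q)}e^d$ and $M'=X'\cup_{(\alpha',q')}e^d$.
\begin{enumerate}[1.]
\item $M$ is a \PD\ complex if and only if $q$ is nonsingular.
\item There is a homotopy equivalence $\Sigma^iM\to\Sigma^iM'$ of degree one if and only if $(X,\alpha,E^iq)\cong(X',\alpha',E^iq')$.
\item The choice in Theorem \ref{thm:main} can be made so that, for $M=W/\partial W$, we have $q=q_W$ and $\alpha$ is the stabilization of $\J(\nu_W\lambda)$.
\end{enumerate}
\end{theorem}

The key step is Proposition \ref{prop:T}: the $d$-dual $T$ of a skeleton of $MO\langle n\rangle$ is a space, and in fact a suspension. The bordism fundamental class of $W$ is then a stable map $T\to M$ between spaces, and we define $q_W$ by its stable Hopf invariant. For framed manifolds one can use $S^d$ in place of $T$, and this is the construction underlying the quadratic forms of Browder, Brown and Ranicki; see \cite{CR}. Proposition \ref{prop:T} is an analogue for complexes of the theorem of \cite{BM} on bundles over spheres. Its proof uses Stolz's idea \cite{Stolz} of bounding Adams filtrations by the Whitehead tower of $SO$.

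Our results do not reach the low dimensions of \cite{LZ}. We also do not compute the element of $bP_d$ that $W$ bounds in Corollary \ref{cor:closed}, nor the kernel of $P$ when $n$ is not generic.

Section \ref{sect:prelim} recalls the stable Hopf invariant and applies it to maps of degree one. Section \ref{sect:thom} introduces $T$. Sections \ref{sect:main}, \ref{sect:susp} and \ref{sect:PD} prove the three theorems and their corollaries. The desuspension results used in Sections \ref{sect:thom} and \ref{sect:PD} are proved in Section \ref{sect:filt}.

\section{Preliminaries}\label{sect:prelim}

We write $\{X,Y\}$ for stable homotopy classes of maps, and $\Sigma Y=Y\wedge S^1$. Condition \eqref{range} implies $k\le n-16$. By the Freudenthal theorem, finite complexes with cells in dimensions $[n-4,n+k+2]$ therefore form the same homotopy category as finite spectra with such cells. We identify the two, and desuspend spaces and maps freely within these dimensions. Duality gives
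\[\pi_d^s(X\wedge Y)=\{X^*,Y\}=\{Y^*,X\},\]
and $\xi^\vee\colon Y^*\to X$ denotes the map corresponding to $\xi\colon X^*\to Y$.

\subsection{The stable Hopf invariant}
Let $\sigma$ be the sign representation of $\Z/2$. Smash the cofibration $(\Z/2)_+\to S^0\to S^\sigma$ with $Y\wedge Y$ and take homotopy orbits. This gives a stable cofibration
\begin{equation}\label{eq:cof}
Y\wedge Y\xra{c}D_2Y\xra{E}\Sigma^{-1}D_2\Sigma Y\xra{\tr}\Sigma^{-1}(\Sigma Y\wedge\Sigma Y).
\end{equation}
The map $c$ is onto in homotopy after inverting $2$, so the image of $E$ is $2$-power torsion.

For connected $Y$ we use the configuration space model of $QY=\Omega^\infty\Sigma^\infty Y$. The James--Hopf map $H\colon QY\to QD_2Y$ is then a continuous natural transformation which sends $Y$ to the base point \cite{CMT}. It gives an operation $H\colon\{A,Y\}\to\{A,D_2Y\}$, natural for maps of spaces in both variables and additive when $A$ is a suspension. We need three properties.
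\begin{enumerate}
\item[(H1)] If $Y$ is $(a-1)$-connected and $i\le3a-2$, then $H$ induces an isomorphism $\pi_i(QY,Y)\cong\pi_i^s(D_2Y)$ \cite{Milgram}. With $P=\partial H^{-1}$ we get an exact sequence
\[\pi_i(Y)\to\pi_i^s(Y)\xra{H}\pi_i^s(D_2Y)\xra{P}\pi_{i-1}(Y)\to\pi^s_{i-1}(Y).\]
\item[(H2)] $\tr H(g)=(g\wedge g)\Delta_A-\Delta_Yg$, where $\Delta$ is the reduced diagonal \cite[Proposition 5.33]{CR}, \cite[Theorems A and B]{Klein}.
\item[(H3)] $H(g\wedge1_Z)=\delta\circ(H(g)\wedge1_Z)$, where $\delta\colon D_2Y\wedge Z\to D_2(Y\wedge Z)$ is induced by $\Delta_Z$. For $Z=S^1$ we have $H\Sigma=EH$ and $\Sigma P=PE$.
\end{enumerate}
The last property holds because a continuous natural transformation of pointed functors commutes with the assembly maps, here $QY\wedge Z\to Q(Y\wedge Z)$ and its analogue for $QD_2$.

\subsection{Stable maps of degree one}
Let $M=X\cup_fe^d$ with $X\in\A$, and let $T=K\cup_je^d$ with $\dim K\le n+k$. Write $p$ for the pinch map of either complex onto $S^d$. If $F$ is $(2n-1)$-connected, then $p$ induces $\pi_d^s(F)\cong\{T,F\}$. The inclusion $X\subset M$ induces isomorphisms on $\pi_d^s$ of smash squares and of $D_2$. Hence
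\[\{T,M\wedge M\}=\pi_d^s(X\wedge X),\qquad\{T,D_2M\}=\pi_d^s(D_2X).\]
In particular $\Delta_M$ defines a class $\lambda_M\in\pi^s_d(X\wedge X)$. In degrees strictly between $0$ and $d$, slant product with $\lambda_M$ is cap product with the top cell. So $M$ satisfies \PD\ if and only if $\lambda_M\colon X^*\to X$ is an equivalence.

For a stable map $g\colon T\to M$ of degree one on the top cell, put
\[g_0=g|_K\in\{K,M\}=[K,X],\qquad q(g)=-H(g)\in\pi_d^s(D_2X).\]

\begin{lemma}\label{lem:deg1}
Suppose that $T$ is a suspension.
\begin{enumerate}
\item $\tr q(g)=\lambda_M$ for every $g$ of degree one.
\item Let $u\in[K,X]$ and $q\in\pi_d^s(D_2X)$. There is a $g$ of degree one with $g_0=u$ and $q(g)=q$ if and only if $f=P(q)+uj$.
\item If $g_0=g'_0$ and $q(g)=q(g')$, then $g'=v_yg$ for some $y\in\pi_d(X)$, where $v_y$ is the composite $M\to M\vee S^d\xra{(1,y)}M$.
\end{enumerate}
\begin{proof}
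(1) This follows from (H2), since $\Delta_T$ is null and $pg=p$.

(2) A stable map with $g_0=u$ is represented by a map $T\to QM$ equal to $u$ on $K$. Its top cell defines $[g]\in\pi_d(QM,X)$ with $\partial[g]=uj$, and every class with this boundary arises so. Let $\chi\in\pi_d(M,X)$ be the characteristic map of the top cell. By the exact sequence
\[\pi_d(QX,X)\to\pi_d(QM,X)\to\pi_d(QM,QX)=\Z,\]
$g$ has degree one exactly when $[g]=\chi-x$ for some $x\in\pi_d(QX,X)$. In that case $q(g)=H(x)$, because $H$ is constant on $M$, and $uj=f-\partial x$. The claim now follows from (H1).

(3) The difference $g'-g$ vanishes on $K$ and has degree zero, so it equals $yp$ with $y\in\pi_d^s(X)$. Additivity of $H$ gives $H(y)=0$, so $y$ comes from $\pi_d(X)$ by (H1). Stably $v_y=1+yp$, whence $v_yg=g+yp=g'$.
\end{proof}
\end{lemma}

\section{The $(n+k+1)$-skeleton of $MO\langle n\rangle$}\label{sect:thom}

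Give the $(n-1)$-connected cover $BO\langle n\rangle$ a CW structure of finite type with one $0$-cell and no other cells below dimension $n$. Let $U$ be its $(n+k+1)$-skeleton, $\gamma$ the universal bundle of virtual rank zero over $U$, and $R=U^\gamma$ its Thom spectrum. For $X\in\A$ we have $\KO(X)=[X,U]=\{X,U\}$.

Write $U=\Sigma A=CA/A$. Trivializing $\gamma$ over $CA$ gives a clutching map $\beta\colon A\to SO$, which factors through $\Omega BO\langle n\rangle$. It presents $R$ as the pushout of $S^0\leftarrow\Sigma^\infty A_+\to\Sigma^\infty CA_+$. Thus there is a cofibration
\begin{equation}\label{eq:R}
S^0\xra{\iota}R\xra{\pi}U\xra{\theta}S^1,\qquad\theta=\Sigma J\circ\Sigma\beta,
\end{equation}
where $J\colon\Sigma^\infty SO\to S^0$ is the stable $J$-map, with a suitable sign. The reduced Thom diagonal $R\to U\wedge R$ is $\pi$ followed by $CA/A\to(CA/A)\wedge CA_+\to U\wedge R$. As $CA$ is contractible, it equals
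\begin{equation}\label{eq:diag}
R\xra{\pi}U\xra{1\wedge\iota}U\wedge R.
\end{equation}

Dualizing \eqref{eq:R} presents $\Sigma^dDR$ as the cofibre of a stable map $j\colon S^{d-1}\to U^*$, which is dual to $\theta$ up to sign. The cells of $U^*$ have dimensions in $[n-1,n+k]$.

\begin{proposition}\label{prop:T}
The stable map $j$ is represented by the suspension of a map of spaces $S^{d-2}\to\Sigma^{-1}U^*$.
\end{proposition}

The proof is given in Section \ref{sect:filt}. Fix such a representative $j$ and put $T=U^*\cup_je^d$. Then $T$ is a suspension, and we fix an identification $\Sigma^\infty T\simeq\Sigma^dDR$ of cofibres. It gives
\begin{equation}\label{eq:TR}
\{T,M\}=\pi_d(M\wedge R),
\end{equation}
under which restriction to $U^*$ corresponds to $1\wedge\pi$. For $\xi\in\KO(X^*)=\{X^*,U\}$ define
\[\J(\xi)\colon S^{d-1}\xra{j}U^*\xra{\xi^\vee}X.\]
This is natural in $X$, and it is additive in $\xi$ because $j$ is a suspension.

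\begin{lemma}\label{lem:red}
Let $\zeta$ be an oriented stable spherical fibration of virtual rank zero over $X\in\A$. Every vector bundle reduction of $\zeta$ comes from a map of oriented spherical fibrations $\zeta\to\gamma$, unique up to homotopy. Passing to Thom spectra gives a bijection from the set of reductions to the set of stable maps $X^\zeta\to R$ of degree one on the bottom cell.
\begin{proof}
Reductions are lifts of $\zeta\colon X\to BSG$ to $BSO$, and maps $\zeta\to\gamma$ are lifts to $U$. The fibre of $U\to BSO$ is connected, and its homotopy groups vanish in degrees $n-1,\dots,n+k$. So each map $X\to BSO$ has a unique lift to $U$ up to vertical homotopy. This proves the first claim.

Maps $\zeta\to\gamma$ are sections of a fibration over $X$ whose fibre is the total space $F$ of the principal $SG$-fibration of $\gamma$. Maps $X^\zeta\to R$ of degree one are sections of a fibration whose fibre is the component $\Omega_1^\infty R$. The Thom construction is a fibrewise map, given on fibres by a map of pairs
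\[(F,SG)\to(\Omega_1^\infty R,\Omega^\infty_1S^0)\]
which is the identity on $SG=\Omega_1^\infty S^0$. The trivialization over $CA$ gives a map $(CA,A)\to(F,SG)$. In
\[\pi_{i-1}(A)=\pi_i(CA,A)\to\pi_i(F,SG)=\pi_i(U)\to\pi_i(R,S^0)=\pi_i^s(U)\]
the first arrow is suspension and the composite is stabilization. Both are isomorphisms for $i\le2n-3$. By the five lemma, $F\to\Omega_1^\infty R$ is an isomorphism on $\pi_i$ for $i\le2n-4$. Since $\dim X\le2n-5$, it induces a bijection on homotopy classes of sections.
\end{proof}
\end{lemma}

\section{Proof of Theorem \ref{thm:main}}\label{sect:main}

Let $W\simeq X$ be an $(n-1)$-connected almost closed $d$-manifold, based on its boundary. Put $M=W/\partial W$ and $\nu=\nu_W$. Lemma \ref{lem:red} gives a well-defined Thom map $\tau_W\colon W^\nu\to R$. With $\rho_W$ the Pontryagin--Thom collapse, the fundamental class of $W$ is
\[[W]\colon S^d\xra{\rho_W}W^\nu/(\partial W)^\nu\xra{\Delta}M\wedge W^\nu\xra{1\wedge\tau_W}M\wedge R.\]
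By \eqref{eq:TR} it is a stable map $g_W\colon T\to M$ of degree one. We define
\[q_W=q(g_W)\in\pi_d^s(D_2X).\]
This class is preserved by orientation-preserving diffeomorphisms. By Lemma \ref{lem:deg1}(1) its transfer is $\lambda=\lambda_M$, so it is nonsingular.

\begin{lemma}\label{lem:restr}
The restriction of $g_W$ to $U^*$ is $(\nu\lambda)^\vee$.
\begin{proof}
We must show that $(1\wedge\pi)[W]=(1\wedge\nu)\lambda$ in $\pi_d^s(M\wedge U)$. Apply the Thom diagonal $R\to U\wedge R$ to $[W]$. By \eqref{eq:diag} the result is $(1\wedge1\wedge\iota)(1\wedge\pi)[W]$. By coassociativity of the diagonal it is also the image of $[W]$ under the map
\[M\xra{\Delta}M\wedge W\xra{1\wedge\nu}M\wedge U,\]
smashed with $R$. Stably this map is $(1\wedge\nu)\lambda p$, and $(p\wedge1)[W]=1\wedge\iota$. Hence the two classes agree after applying $1\wedge1\wedge\iota\colon M\wedge U\to M\wedge U\wedge R$. The cofibre $M\wedge U\wedge U$ of this map is $(3n-1)$-connected, so the map is injective on $\pi_d^s$.
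\end{proof}
\end{lemma}

Now let $M=X\cup_fe^d$ be any \PD\ complex with $X\in\A$. The mapping cylinder $N$ of $f$, with $\partial N=S^{d-1}$, is an oriented Poincar\'e pair with $N/\partial N=M$. Let $\mathcal S(f)$ be the set of homotopy equivalences $e\colon(W,\partial W)\to(N,\partial N)$ of degree one from smooth manifolds, modulo diffeomorphism and homotopy of pairs. We also write $e$ for the induced map $W/\partial W\to M$.

\begin{proposition}\label{prop:str}
The assignment $(W,e)\mapsto eg_W$ is a bijection from $\mathcal S(f)$ to the set of stable maps $T\to M$ of degree one.
\begin{proof}
Let $\zeta$ be the Spivak fibration of $(N,\partial N)$, with collapse map $\rho\colon S^d\to N^\zeta/(\partial N)^\zeta$. Each $e$ is covered by a map of spherical fibrations $b\colon\nu_W\to\zeta$ taking $\rho_W$ to $\rho$, unique up to homotopy \cite[Chapter I]{Browder}. This makes $\nu_W$ a reduction of $\zeta$, the normal invariant of $e$. Both $N$ and $\partial N$ are simply connected and $d\ge6$. So the $\pi$-$\pi$ theorem \cite[Theorem 3.3 and Chapter 10]{WallBook} and the $h$-cobordism theorem show that the normal invariant is a bijection from $\mathcal S(f)$ to the set of reductions of $\zeta$.

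By Lemma \ref{lem:red}, it follows that $(W,e)\mapsto\tau=\tau_W\circ\mathrm{Th}(b)^{-1}$ is a bijection onto the stable maps $N^\zeta\to R$ of degree one. The composite $\Delta\rho\colon S^d\to M\wedge N^\zeta$ is a Spanier--Whitehead duality. Hence $\tau\mapsto(1\wedge\tau)\Delta\rho$ is a bijection $\{N^\zeta,R\}\to\pi_d(M\wedge R)$, and it preserves degrees. Since $b$ takes $\rho_W$ to $\rho$, we have $(1\wedge\tau)\Delta\rho=(e\wedge1)[W]$.
\end{proof}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Formula \eqref{eq:f} follows from Lemmas \ref{lem:deg1}(2) and \ref{lem:restr}, and its suspension is given by (H3). This proves part 3.

Let $(X,q,\nu)$ be a triple. Put $\lambda=\tr q$, $f=P(q)+\J(\nu\lambda)$ and $M=X\cup_fe^d$. By Lemma \ref{lem:deg1} there is a stable map $g\colon T\to M$ of degree one with $g_0=(\nu\lambda)^\vee$ and $q(g)=q$, and $\lambda_M=\lambda$. So $M$ satisfies \PD, and Proposition \ref{prop:str} gives $(W,e)$ with $eg_W=g$. Identify $W$ with $X$ by $e$. Then $q_W=q$, and $\nu_W\lambda=\nu\lambda$ by Lemma \ref{lem:restr}, so $\nu_W=\nu$. Thus every triple is realized.

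Let $h\colon W\to W'$ be an isomorphism of triples, and use it to identify both manifolds with one complex $X$. By \eqref{eq:f} they have the same attaching map $f$. So the identifications give $(W,e),(W',e')\in\mathcal S(f)$ with $e'h\simeq e$ as maps $W\to N$. The stable maps $eg_W$ and $e'g_{W'}$ have the same restriction to $U^*$ and the same Hopf invariant. By Lemma \ref{lem:deg1}(3), $e'g_{W'}=v_yeg_W$ for some $y\in\pi_d(X)$. Pinching off a disc in the interior of the cylinder realizes $v_y$ by a self-equivalence of $(N,\partial N)$ which is the identity on $X$. By Proposition \ref{prop:str}, $(W,v_ye)=(W',e')$ in $\mathcal S(f)$. Hence $h$ is homotopic to an orientation-preserving diffeomorphism. This proves part 2 and the injectivity in part 1.

Finally, the pinch map $M\#M'\to M\vee M'$ takes $g_{W\natural W'}$ to $g_W+g_{W'}$, as one sees by projecting to each summand. Since $T$ is a suspension, $H$ is additive, and $q_{W\natural W'}=q_W+q_{W'}$.
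\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Two closed manifolds have diffeomorphic disc complements exactly when they differ by a homotopy sphere. This gives the first claim.

By \cite[Section 2 and Theorem 3.1]{BHS2} there is a sublinear $\epsilon$ with the following property. If $k\le\frac25n-\epsilon(n)$, then the boundary of an $(n-1)$-connected almost closed $d$-manifold lies in $bP_d$, and the inertia group of a closed one lies in $bP_{d+1}$. The group $bP_m$ is zero for odd $m$. For even $m$ it is finite cyclic, generated by the boundary of the Milnor or Kervaire plumbing \cite{KM}. The remaining claims follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:period}]
Let $L$ be a positive multiple of $\max(8,2^{\phi(k+1)})$. By connectivity,
\[\pi_d^s(D_2X)=\pi_d^s\big(S^{k+1}_+\wedge_{\Z/2}(X\wedge X)\big).\]
The sum of $L$ copies of the Hopf line bundle over $\mathbb RP^{k+1}$ is trivial. So $S^{k+1}_+\wedge S^{L\sigma}\cong S_+^{k+1}\wedge S^L$ equivariantly. This gives a natural isomorphism $\pi^s_d(D_2X)\cong\pi^s_{d+2L}(D_2\Sigma^LX)$ which commutes with the transfer up to sign. Bott periodicity gives $\KO(X)\cong\KO(\Sigma^LX)$. Hence $\Sigma^L$ identifies the monoids of triples for $(n,k)$ and $(n+L,k)$.
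\end{proof}

\section{Proof of Theorem \ref{thm:susp}}\label{sect:susp}

Here $k=2$, and \eqref{range} holds for all $n\ge20$. By \eqref{eq:cof}, $\Lambda(X)$ is the cokernel of $c$ on $\pi_d^s$. The cross term of $D_2(X\vee Y)=D_2X\vee D_2Y\vee(X\wedge Y)$ lies in the image of $c$, so $\Lambda$ is an additive functor. Part 1 of Theorem \ref{thm:susp} therefore follows from Theorem \ref{thm:main} and the naturality of $P$ and $\J$.

Let $C$ be an elementary complex with $H_n(C;\F)\ne0$. Let $Z$ be $C$ or $\Sigma C$, with bottom cell $x$ in dimension $m$. When they are present, denote the other cells by $y,w$ in dimension $m+1$ and $z$ in dimension $m+2$, so that
\[\partial y=2^rx,\qquad\partial z=2^sw\ \text{ or }\ 0,\qquad\Sq^2_*z=x.\]
We put $r=\infty$ if $y$ is absent. The reduced cellular complex of $Z$ is $K\oplus K'$, where $K=\langle x,y\rangle$ and $K'=\langle w,z\rangle$. So the chain complex of $D_2Z$ is $D_2K\oplus(K\otimes K')\oplus D_2K'$ up to homotopy.

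Write $e_i$ for the generators of the standard free resolution for the group $\Z/2$, omitting $e_0$. Computing with this resolution gives
\begin{equation}\label{eq:HD2}
\begin{tabular}{ccc}
\toprule
&$H_{2m+1}(D_2K)$&$H_{2m+2}(D_2K)$\\\midrule
$m$ even&$\Z/2\langle e_1x^2\rangle$&$\Z/2\langle v\rangle$\\
$m$ odd&$\Z/2^{r+1}\langle b\rangle$&$\Z/2\langle e_2x^2\rangle$\\\bottomrule
\end{tabular}
\end{equation}
where $v=y^2+2^re_1xy+2^{2r-1}e_2x^2$ and $b=yx+2^{r-1}e_1x^2$. The entries with $v$ and $b$ are zero if $r=\infty$. The relations in degree $2m+1$ are $\partial(e_2x^2)=2e_1x^2$ for even $m$, and $\partial(y^2-2^re_1yx)=2^{r+1}b$ for odd $m$. In homology the transfer kills $e_1x^2$, and it sends $b$ to a generator of $H_{2m+1}(K\otimes K)=\Z/2^r$. The Nishida and Cartan formulas give
\begin{equation}\label{eq:Sq}
\begin{gathered}
\Sq^2_*(e_2x^2)=\tbinom m2x^2,\qquad\Sq^2_*(y^2)=\delta_rx^2,\\
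\Sq_*^2(xz)=x^2,\qquad\Sq^2_*(yw)=\Sq^2_*(w^2)=0,
\end{gathered}
\end{equation}
where $\delta_1=1$ and $\delta_r=0$ for $r>1$.

\begin{lemma}\label{lem:table}
The groups $\Lambda(C)$ are as stated in Theorem \ref{thm:susp}. For $C=C_\eta$, $C_r$ and $C_r^s$ with $s\ge r$, the Hurewicz map identifies $\Lambda(C)$ with the cokernel of $c$ on $H_d$.
\begin{proof}
If $H_n(C;\F)=0$, then $D_2\Sigma C$ is $2$-locally $(2n+3)$-connected and $\Lambda(C)=0$. Otherwise take $Z=\Sigma C$ and $m=n+1$. By \eqref{eq:cof}, $\Lambda(C)$ is the kernel of $\tr\colon\pi^s_{2m+1}(D_2Z)\to\pi^s_{2m+1}(Z\wedge Z)$.

For a $(2m-1)$-connected spectrum $F$ we have Whitehead's exact sequence
\[H_{2m+2}(F)\xra{\Sq^2_*}H_{2m}(F;\F)\xra{\eta}\pi_{2m+1}(F)\to H_{2m+1}(F)\to0.\]
The extension is determined as follows. If a chain $u$ has boundary $2^ta$ with $t\ge1$, then a lift $\tilde a$ of $a$ satisfies $2^t\tilde a=\eta\Sq^2_*u$.

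Since $\tr(x^2)$ is $0$ or $2(x\wedge x)$, the snake lemma gives an exact sequence
\[0\to\langle\eta x^2\rangle\to\Lambda(C)\to\Lambda'\xra{\partial'}\langle\eta(x\wedge x)\rangle.\]
Here $\Lambda'$ is the kernel of $\tr$ on $H_{2m+1}(D_2Z)$, which by \eqref{eq:cof} is the cokernel of $c$ on $H_d(D_2C)$. By \eqref{eq:HD2}, $\Lambda'=0$ if $m$ is odd and $r=\infty$. Otherwise $\Lambda'=\Z/2$, generated by $e_1x^2$ or $2^rb$.

For $C_\eta$ and $C_r$ the chain $x\otimes z$ is a cycle. For $C_r^s$ with $s\ge r$, so is $x\otimes z\pm2^{s-r}y\otimes w$. In these cases $\eta(x\wedge x)=0$, hence $\eta x^2=0$ and $\Lambda(C)=\Lambda'$. This gives the last two rows of the table.

In the remaining cases the $(2m+2)$-cycles of $Z\wedge Z$ reduce modulo $2$ to combinations of $y\otimes w$, $w\otimes y$ and $w\otimes w$. So $\eta(x\wedge x)\ne0$. By \eqref{eq:HD2} and \eqref{eq:Sq}, $\eta x^2=0$ exactly when $m\equiv3\pmod4$, or $m$ is even and $r=1$.

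Suppose that $m$ is even. Then $e_1x^2$ comes from $D_2S^m$. Apply \eqref{eq:cof} to $S^n$, and recall that $D_2S^n=\Sigma^n\mathbb RP_n^\infty$. The transfer on the cell $e_1x^2$ is detected by $\Sq^2$ on the bottom class of $\mathbb RP_n^\infty$, so it is $\binom n2\eta$. Thus $\partial'\ne0$ exactly when $n\equiv3\pmod4$. For $n\equiv1\pmod4$, twice a lift of $e_1x^2$ is $\eta\Sq^2_*(e_2x^2)=\eta x^2$. This gives the columns $n\equiv1,3$.

Suppose that $m$ is odd and $r<\infty$. Then $\partial'(2^rb)=2^r\tr(\tilde b)=\eta\Sq^2_*(y\otimes y)$, which is nonzero exactly when $r=1$. For $r\ge2$ we have $2^{r+1}\tilde b=\eta\Sq^2_*(y^2)=0$, so the extension splits. If $r=\infty$, then $\Lambda(C)=\langle\eta x^2\rangle$. This gives the columns $n\equiv0,2$.
\end{proof}
\end{lemma}

For $C=C_\eta$ or $C^r_r$ and $q\in\pi_d^s(D_2C)$, let $\varepsilon(q)\in\F$ be the coefficient of $xz$ in the mod $2$ Hurewicz image of $q$. It is also the coefficient of $x\otimes z$ in that of $\tr q$.

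\begin{lemma}\label{lem:eps}
$\varepsilon(q)=1$ if and only if $C$ is special and $Eq\ne0$.
\begin{proof}
Use \eqref{eq:HD2} with $Z=C$ and $m=n$. Modulo $yw$ and $w^2$, the mod $2$ Hurewicz image of $q$ is $\varepsilon(q)xz+\mu\omega$. Here $\omega=e_2x^2$ for odd $n$ and $\omega=y^2$ for even $n$, and we put $\mu=0$ if $\omega$ is absent. By Lemma \ref{lem:table}, $\mu\ne0$ exactly when $Eq\ne0$. The operation $\Sq^2_*$ kills spherical classes. So \eqref{eq:Sq} gives $\varepsilon(q)=\binom n2\mu$ for odd $n$, and $\varepsilon(q)=\delta_r\mu$ for even $n$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:susp}]
Only part 3 remains. By Theorem \ref{thm:main} the classes $\xi_i$ are unconstrained. So we must decide when $X=\bigvee X_i$ has a nonsingular form $q$ with $Eq=(\kappa_i)$.

A self-map of an elementary complex without odd torsion is a $2$-local equivalence if and only if it is nonzero on the lowest mod $2$ homology group. For the Chang complexes this follows from $\Sq^2_*z=x$. The $2$-local endomorphism rings are therefore local. Consequently a map between wedges of elementary complexes is a $2$-local equivalence if and only if each isotypic diagonal block is one.

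Suppose that $q$ exists, and let $M$ be a corresponding \PD\ complex. Then $X^*\simeq X$, which gives (a). The block of $\tr q$ for $S^{n+1}$ is alternating modulo $2$, so it has even size. Let $C=C_\eta$ or $C_r^r$, and let $x_i\in H^n(M;\F)$ be the bottom classes of the summands $X_i=C$. The matrix $\langle x_i\Sq^2x_j,[M]\rangle$ is invertible. It is symmetric, because $\Sq^2(x_ix_j)=0$ and
\[\Sq^1x_i\cdot\Sq^1x_j=\Sq^1(x_i\Sq^1x_j)=0.\]
Its diagonal entries are $\varepsilon(q_i)$, where $q_i$ is the projection of $q$ to $X_i$. If they all vanish, the matrix is alternating and has even size. Lemma \ref{lem:eps} now gives (b).

Conversely, assume (a) and (b). If $C$ is special and some $\kappa_i\ne0$ with $X_i=C$, then an automorphism of $X$ makes all these $\kappa_i$ nonzero, since $\Lambda(C)=\Z/2$. So $(X,(\kappa_i))$ is a sum of pieces of two kinds, which we treat separately. Note first that $2(x\otimes z)$ is spherical in $C_\eta\wedge C_\eta$. Hence the integral coefficient of $xz$ in a form $q$ on $C_\eta$ can be made $0$ or $1$ without changing $Eq$. We always do so.

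The first kind is a special $C$ with $\kappa\ne0$. Any $q$ with $Eq=\kappa$ has $\varepsilon(q)=1$, so it is $2$-locally nonsingular. This is enough for $C_r^r$. For $C_\eta$ the Hurewicz image of $\tr q$ is $x\otimes z\pm z\otimes x$, so $q$ is nonsingular.

The second kind is $C\vee C^*$ with classes $\kappa,\kappa'$, both zero if $C$ is special. Choose lifts $q_1,q_2$ of $\kappa,\kappa'$, taking zero lifts of zero classes. Put $q=q_1+q_2+c(\mu)$, where $\mu\in\pi_d^s(C\wedge C^*)$ is the duality. With $\lambda_i=\tr q_i$, the map $\tr q$ has the form $\left[\begin{smallmatrix}1&\lambda_1\\\lambda_2&1\end{smallmatrix}\right]$. It is invertible if $1-\lambda_1\lambda_2$ is.

If $C$ is $S^{n+1}$ or an odd-primary Moore space, then $\lambda_1=0$. Otherwise either $C\not\simeq C^*$ or $\varepsilon(q_1)=0$. So $\lambda_1\lambda_2$ is not a $2$-local unit, and $1-\lambda_1\lambda_2$ is one. Moreover $\lambda_1$ is rationally trivial, by our normalization for $C_\eta$ and for degree reasons in the other cases. As $C$ has no odd torsion, $1-\lambda_1\lambda_2$ is the identity on $\Z[\frac12]$-homology. So $q$ is nonsingular.
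\end{proof}

\begin{example}
Let $n\equiv5\pmod8$, $n\ge21$, and let $H_*(M)$ be torsion-free. Then all $\xi_i$ vanish. Let $\kappa$ generate $\Lambda(S^n)=\Z/4$ and put $\omega=P(\kappa)$. The class $i_*\kappa$ generates $\Lambda(C_\eta)$, and a map $C_\eta\to S^n$ of degree two sends it to $2\kappa$. Row operations then show that $\Sigma M$ is a wedge of spheres, copies of $\Sigma C_\eta$, and one of
\[S^{2n+3},\qquad S^{n+1}\cup_{2\omega}e^{2n+3},\qquad\Sigma C_\eta\cup_{i\omega}e^{2n+3},\qquad S^{n+1}\cup_\omega e^{2n+3}.\]
\end{example}

\begin{remark}
The complexes $C^s$ and $C^s_r$ do not appear in the description of the skeleton in \cite[Proposition 3.4]{LZ}. Theorem \ref{thm:susp} shows that they have to be included.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:indec}]
Take $X=\bigvee_{r=1}^NC_r^r$, with all $\kappa_r\ne0$ and $\nu=0$. The resulting $W$ is parallelizable of signature zero, and $4$ divides $d$. So $\partial W$ is the standard sphere \cite{KM}, and $W$ closes up to a smooth manifold $M$.

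Suppose that $\Sigma M$ splits. The summand without the top class is a retract of $\Sigma X$. So there is a wedge projection $u\colon X\to C=C_r^r$ with $\Sigma(uf)=0$. By \eqref{eq:f} this says $PE(u_*q_W)=0$. By (H1) and (H3), $E(u_*q_W)=EH(y)$ for some $y\in\pi_d^s(C)$. This class is nonzero by condition (b), since $C$ occurs only once. Lemma \ref{lem:eps} then gives $\tr H(y)\ne0$. This contradicts (H2), because $S^d$ and $C$ are suspensions.
\end{proof}

\section{Proof of Theorem \ref{thm:PD}}\label{sect:PD}

From now on, filtration means mod $2$ Adams filtration, and $\Ext$ is taken over the mod $2$ Steenrod algebra. We use the following result, which is proved in Section \ref{sect:filt}.

\begin{proposition}\label{prop:high}
Let $Y$ be an $(a-1)$-connected finite complex, and let $0\le t\le a-4$. If $y\in\pi^s_{2a+t}(Y)$ has filtration at least $t+4$, then $H(\Sigma y)=0$.
\end{proposition}

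\begin{lemma}\label{lem:generic}
Let $n$ be $k$-generic. Suppose that $i-m\in[n-1,n+k+1]$ whenever the finite spectrum $Y$ has an $m$-cell. Then every element of $\pi_i^s(Y)$ has filtration at least $k+9$.
\begin{proof}
The $E_1$-term of the May spectral sequence is polynomial on classes of bidegree $(s,t)=(1,2^a-2^b)$ \cite[Section 3.2]{Ravenel}. Genericity therefore gives $\Ext^{s,s+u}(\F,\F)=0$ for $s\le k+8$ and $n-1\le u\le n+k+1$. Filtering $H^*(Y;\F)$ by degree, we get $\Ext^{s,s+i}(H^*(Y;\F),\F)=0$ for $s\le k+8$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:PD}]
Apply Lemma \ref{lem:generic} and Proposition \ref{prop:high} to $\pi^s_{d-1}(\Sigma^{-1}X)$, with $a=n-1$ and $t=k+1$. With (H3), this shows that $H$ vanishes on $\pi^s_{d+i}(\Sigma^iX)$ for all $i\ge0$. So there are exact sequences
\begin{equation}\label{eq:ses}
0\to\pi^s_{d+i}(D_2\Sigma^iX)\xra{P}\pi_{d-1+i}(\Sigma^iX)\to\pi^s_{d-1}(X).
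\end{equation}

To split them, let $V$ be an $(n+k+2)$-skeleton of the $(n-1)$-connected cover of the spectrum $S^1$. Then $V^*$ has cells in dimensions $[n-2,n+k]$. Let $y\in\pi_{d-1}^s(V^*)$ be dual to $V\to S^1$. If $Y$ has cells in dimensions $[n-1,n+k]$, then $\{Y^*,V\}\cong\{Y^*,S^1\}$. Dually, $u\mapsto uy$ is an isomorphism $[V^*,Y]\to\pi^s_{d-1}(Y)$.

Apply Lemma \ref{lem:generic} and Proposition \ref{prop:high} to $\Sigma^{-2}y$, with $a=n-4$ and $t=k+5$. By (H1), $y$ is represented by a suspension $\tilde y\colon S^{d-1}\to V^*$. Then $\psi(uy)=u\tilde y$ defines a natural homomorphism $\psi\colon\pi_{d-1}^s(Y)\to\pi_{d-1}(Y)$ which is a section of stabilization. The maps $\Sigma^i\psi$ split \eqref{eq:ses}, and suspension becomes $1\oplus E$ by (H3).

For part 1, write $\alpha=uy$, so that $M$ is attached by $P(q)+u\tilde y$. Lemma \ref{lem:deg1}, applied to the suspension $V^*\cup_{\tilde y}e^d$, gives $\lambda_M=\tr q$.

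For part 2, an equivalence $\Sigma^iM\to\Sigma^iM'$ of degree one exists if and only if some equivalence $\Sigma^iX\to\Sigma^iX'$ preserves the attaching maps. This follows from cellular approximation and the relative Hurewicz theorem. Every such equivalence is the $i$-fold suspension of an equivalence $X\to X'$, so the claim follows from naturality of the splitting.

For part 3, take $Y=U^*$ and choose $\psi(j)$ as the representative in Proposition \ref{prop:T}. It is a composite of two suspensions. By naturality $\J$ then takes values in the image of $\psi$, and \eqref{eq:f} is the asserted decomposition.
\end{proof}

\section{Hopf invariants of high Adams filtration}\label{sect:filt}

Let $I$ be the fibre of $S^0\to H\F$. A stable map to $F$ has filtration at least $s$ if it lifts to $F\wedge I^{\wedge s}$, or equivalently if it is a composite of $s$ maps which vanish in mod $2$ homology. Composition and smash products do not lower filtration.

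\begin{lemma}\label{lem:skel}
Let $F_s\to\dots\to F_0$ be maps of connective spectra of finite type, each zero on mod $2$ homology in degrees at most $N$. If $B$ is a finite spectrum of dimension at most $N$, then any composite $B\to F_s\to F_0$ has filtration at least $s$.
\begin{proof}
We may localize at $2$ and give each $F_i$ a minimal cell structure. The composite then factors through the $N$-skeleta, and the maps between these vanish in mod $2$ homology.
\end{proof}
\end{lemma}

The next lemma has no hypothesis on the torsion in the homology of $Y$.

\begin{lemma}\label{lem:vanish}
Let $Y$ be an $(a-1)$-connected finite complex and $t\ge0$. Suppose that $x\in\pi^s_{2a+t}(D_2Y)$ has filtration at least $s$, where $2s\ge t+3$. Then $Ex=0$.
\begin{proof}
Let $\bar S$ be the fibre of $S^0\to H\Z$. In spectra with a $\Z/2$-action, the composite $S^0\to S^\sigma\to S^\sigma\wedge H\Z$ is a class in $H^1(\Z/2;\Z^-)$, where $\Z^-$ is the sign module. This group is generated by the Bockstein of $1\in H^0(\Z/2;\F)$. So the composite factors equivariantly through $S^0\to H\F$, and $I\to S^0\to S^\sigma$ lifts equivariantly to $S^\sigma\wedge\bar S$. Smash with $Y\wedge Y$ and take homotopy orbits. We find that
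\[D_2Y\wedge I\to D_2Y\xra{E}\Sigma^{-1}D_2\Sigma Y\]
factors through $G=\Sigma^{-1}D_2\Sigma Y\wedge\bar S$. Hence $Ex$ is the image of a class $x'\in\pi_{2a+t}(G)$ of filtration at least $s-1$.

The spectrum $G$ is $(2a+1)$-connected. The groups $H_*(H\Z;\Z_{(2)})$ are killed by $2$ in positive degrees. So $H^*(\bar S;\F)$, and hence $H^*(G;\F)$, is free over the exterior algebra on $\Sq^1$. For such a module $L$, zero below degree $l$, Adams' vanishing theorem \cite[Theorem 2.1]{Adams} gives
\[\Ext^{s',s'+u}(L,\F)=0\qquad\text{for }u-l<2s'-2.\]
Here $u-l=t-2$ and $s'\ge s-1$, so the inequality holds. Thus $x'$ has odd order. Since $Ex$ has $2$-power order, it is zero.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:T}]
We use the following consequence of Stong's calculation \cite{Stong}; see \cite[Section 12]{Stolz} and \cite[Section 10]{BHS1}. For $m\equiv0,1,2,4\pmod8$, the map
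\[\Omega BO\langle m+1\rangle\to\Omega BO\langle m\rangle\]
is zero on reduced mod $2$ homology in degrees below $2^{\phi(m)}-1$.

This range contains all degrees up to $\dim A\le n+k$ as soon as $\phi(m)>\lceil\log_2n\rceil$. The number of such $m\le n-1$ is $s=\phi(n-1)-\lceil\log_2n\rceil$. By Lemma \ref{lem:skel}, the clutching map $\beta\colon A\to SO$ has stable filtration at least $s$. Since $2\phi(n-1)\ge n-2$, condition \eqref{range} gives $2s\ge k+6$.

Now $\Sigma\beta$ is a map of spaces, so \eqref{eq:R} gives $H(\theta)=H(\Sigma J)\circ\Sigma\beta$. Thus $H(\theta)$ has filtration at least $s$.

Put $Z=\Sigma^{-3}U^*$. The duality $\mu\colon S^{d-3}\to U\wedge Z$ is a map of spaces, because $U\wedge Z$ is $(2n-5)$-connected. Up to sign, $\Sigma^{-2}j$ is the stable map
\[j''=(\theta\wedge1_Z)\mu\colon S^{d-3}\to S^1\wedge Z.\]
By (H3), $H(j'')=\delta\circ(H(\theta)\wedge1_Z)\circ\mu$, which has filtration at least $s$. Apply Lemma \ref{lem:vanish} with $Y=S^1\wedge Z$, $a=n-3$ and $t=k+3$. It gives $H(\Sigma j'')=EH(j'')=0$. By (H1), $\Sigma j''$ is represented by a map of spaces $S^{d-2}\to\Sigma^{-1}U^*$.
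\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:high}]
For an $(a-1)$-connected spectrum $F$ and $i\le3a-2$, the Goodwillie tower of $\Sigma^\infty\Omega^\infty$ \cite{AK} gives a natural exact sequence
\[H_i(D_2F;\F)\to\tilde H_i(\Omega^\infty F;\F)\to H_i(F;\F).\]
Put $F_l=Y\wedge I^{\wedge l}$. These spectra are $(a-1)$-connected. The maps $F_{l+1}\to F_l$ vanish in mod $2$ homology, and therefore so do the maps $D_2F_{l+1}\to D_2F_l$. By the exact sequence, $\Omega^\infty F_{l+2}\to\Omega^\infty F_l$ vanishes on reduced mod $2$ homology in degrees at most $3a-2$.

By hypothesis, $H(y)$ factors as
\[S^{2a+t}\to\Sigma^\infty\Omega^\infty F_{t+4}\to\dots\to\Sigma^\infty\Omega^\infty F_0=\Sigma^\infty QY\to D_2Y.\]
By Lemma \ref{lem:skel} it has filtration at least $\lfloor(t+4)/2\rfloor\ge(t+3)/2$. Lemma \ref{lem:vanish} now gives $H(\Sigma y)=EH(y)=0$.
\end{proof}

\end{document}
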